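# Nonlinear stability of the magnetic compactification $\mathbb R^{1+3}\times S^2$ in six-dimensional Einstein–Maxwell theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Randjbar-Daemi–Salam–Strathdee vacuum, the product of Minkowski space with a round sphere supported by magnetic flux, is globally nonlinearly stable. The data are small, have no symmetry, and are Schwarzschild outside a compact set. The massless modes form an Einstein–Yang–Mills system, and infinitely many massive modes are charged under its non-abelian gauge group. The proof combines gauge-invariant energy estimates, a covariant Kirchhoff formula on $\mathbb R\times\mathbb H^3$, and a normal form for the current of the massive modes.

## 1. Introduction

Let $(S^2,\gamma_0)$ be the unit sphere, with area form $\epsilon$. For a Lorentzian metric $g$ and a two-form $\mathcal F$ on a six-dimensional manifold, consider the Einstein–Maxwell equations with cosmological constant $\frac12$:
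$$
\mathrm{Ric}_{MN}=\mathcal F_{MP}\mathcal F_N{}^P+\tfrac18(2-\mathcal F_{PQ}\mathcal F^{PQ})g_{MN},\qquad d\mathcal F=0,\qquad d*\mathcal F=0.\tag{1.1}
$$
The pair $(g_4+\gamma_0,\epsilon)$ is a solution whenever $g_4$ is Ricci-flat. We call it the *vacuum* when $g_4$ is the Minkowski metric $\eta$. Our result is the following.

**Theorem 1.1.** *There is an integer $n_0$ such that for every $\varepsilon>0$ there is $\varepsilon_0>0$ with the following property. Consider smooth initial data for (1.1) on $\mathbb R^3\times S^2$ which satisfy the constraints and are $\varepsilon_0$-close in $C^{n_0}$ to the vacuum data. Suppose that for $r\ge1$ they coincide with the data on a static slice of Schwarzschild$\,\times S^2$. Then their maximal globally hyperbolic development is causally geodesically complete.*

*Moreover, the future of a hyperboloidal slice fibres in spheres over $\{t>0,\ s=\sqrt{t^2-r^2}\ge4\}\subset\mathbb R^{1+3}$. The solution is Schwarzschild$\,\times S^2$ for $t-r\le1$, and for $t-r\ge1$ it satisfies*
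$$
|h|\le \varepsilon\,\frac{1+\log(t/s)}{t},\qquad |F|\le\frac{\varepsilon}{ts},\qquad \|v\|_{C^2(S^2)}\le \frac{\varepsilon}{t^{3/2}}.
$$
*Here $h$ is the perturbation of the four-dimensional metric, $F$ is the curvature of a $U(2)$ connection, and $v$ contains all other components of the solution. These fields and their norms are defined in Section 2. The same holds to the past.*

Appendix A constructs an infinite-dimensional family of such data. We do not treat more general behavior at spatial infinity.

The linear stability of the vacuum was established by Randjbar-Daemi, Salam and Strathdee [RSS] in 1983. To our knowledge its nonlinear stability has been open, as has that of every compactification of Minkowski space with a non-abelian Kaluza–Klein gauge field.

The closest results concern Ricci-flat fibres, whose Killing fields commute. Andersson, Blue, Wyatt and Yau [ABWY] treat special holonomy fibres with at least nine noncompact space dimensions, also for data that are Schwarzschild outside a compact set. Huneau, Stingo and Wyatt [HSW] treat $\mathbb R^{1+3}\times S^1$ with general asymptotically flat data. In four dimensions, the stability of Minkowski space [CK, LR] was extended to a neutral massive field in [LM, IP]. For Einstein–Yang–Mills without charged matter, see [Fr] for hyperboloidal data and [MY, Gh] for the exterior region.

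We split the solution into waves and Klein–Gordon fields by the spectrum of the fibre, as Metcalfe, Sogge and Stewart [MSS] and Ettinger [Et] do on fixed backgrounds. We also use Klainerman's integration along rays [Kl], the unequal growth rates for massless and massive energies of [LM, HSW], and the weak null structure of [LR]. Our Kirchhoff formula is a version of those in [EM, KR], and the normal form is in the spirit of Shatah [Sh].

The new difficulty is that the massive modes carry a non-abelian current of the critical size $s^{-3}$. The Yang–Mills equation is scale invariant, so it must be estimated without any loss. But its field keeps rotating the charges, and we have no loss-free bound for their spatial derivatives. We show that a covariant *time* derivative of the non-oscillating part of the current suffices. This argument needs a $U(2)$-covariant gauge, in which the equations lose derivatives. We recover them from a separate energy estimate for gauge-invariant quantities.

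Section 2 fixes the gauge, and Section 3 computes the linearized operator. Section 4 contains the linear decay estimates. Section 5 describes the nonlinear equations, and Section 6 proves Theorem 1.1. We write $a\lesssim b$ for $a\le Cb$, where $C$ depends only on the number of derivatives involved. A constant is *absolute* if it does not depend even on that.

## 2. Background

### 2.1. Physical motivation

Kaluza–Klein theory obtains gauge fields from the isometries of a compact fibre. A Ricci-flat fibre yields only abelian fields. A curved fibre has to be supported by matter, a mechanism known as spontaneous compactification [CS]. The vacuum of (1.1) is the basic example. Its massless fields are the graviton and the gauge fields of $\mathfrak u(2)=\mathfrak{su}(2)\oplus\mathfrak u(1)$.

### 2.2. Hyperboloidal coordinates

Inside the future light cone put
$$t=s\cosh\rho,\qquad r=s\sinh\rho,\qquad \tau=\log s,\qquad q=t-r=se^{-\rho}.$$
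Then $\eta=-ds^2+s^2g_{\mathbb H^3}$. We will constantly use that $e^\rho\le s$ where $q\ge1$.

The norm $|T|$ of a tensor is taken with respect to $ds^2+s^2g_{\mathbb H^3}$. Using unit frames, we regard $T$ as a collection of $s$-dependent tensors on $\mathbb H^3$. We write $\nabla$ for the Levi-Civita derivative of the unit hyperbolic metric. The flat derivative $\partial$ is a combination of $\partial_s$, $s^{-1}\nabla$ and $s^{-1}$, with parallel coefficients.

The Euclidean norm of the Cartesian components is $|T|_C$. In $|\nabla^iT|_C$ these components are differentiated as scalars. We set $|\cdot|_*=|\cdot|+|\cdot|_C$.

To compare the norms, complete $e_\pm=e^{\pm\rho}(\partial_t\pm\partial_r)$ to a frame by unit angular vectors. The *weight* of a component of a covariant tensor is the number of its arguments $e_-$ minus the number of its arguments $e_+$. If $T_{(p)}$ denotes the components of weight $p$, then
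$$|T|\approx\sum_p|T_{(p)}|,\qquad |T|_C\approx\sum_pe^{p\rho}|T_{(p)}|.\tag{2.1}$$

### 2.3. Wave coordinates

In outgoing Kerr–Schild coordinates, the Schwarzschild metric of mass $m$ is $\eta+2mr^{-1}dq^2$. Normalize $q$ to equal $2$ on the initial sphere $r=1$. The future development is then Schwarzschild$\,\times S^2$ for $q\le2$.

Take a cutoff $\varpi(\rho)$ equal to $0$ for $\rho\le\frac12$ and to $1$ for $\rho\ge1$. Set
$$h_b=\frac{2m\varpi}{r}(\partial_t+\partial_r)^{\otimes2},\qquad f^\nu=-\partial_\mu h_b^{\mu\nu}.$$
Then $|\partial^jh_b|\lesssim|m|s^{-1-j}e^{-3\rho}$.

By local existence and Cauchy stability [CB], the solution extends past a hyperboloid $s=4$ and is close to the vacuum there. From that slice on, we define functions $x^\nu$ by
$$\Box_gx^\nu=f^\nu(x).\tag{2.2}$$
Their Cauchy data are chosen close to those of the vacuum coordinates, and equal to those of the Kerr–Schild coordinates for $q\le1$. The Kerr–Schild coordinates solve (2.2), so they agree with $x$ throughout $q\le1$.

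### 2.4. Gauge fixing on the spheres

The level sets of $x$ are spheres. Let $\gamma$ be their metric and $K_\gamma$ their Gauss curvature, and write $\mathcal F=b\,\mathrm{vol}_\gamma$ on them. Let $e_\mu$ be the lift of $\partial_\mu$ orthogonal to the spheres, and put $G_{\mu\nu}=g(e_\mu,e_\nu)$.

The flux is $4\pi$. Hence $\mathcal F=d\mathcal A$ for a connection $\mathcal A$ on a circle bundle that restricts to the Hopf bundle on each sphere. Let $\mathcal A_0$ be the standard connection on the Hopf bundle.

An infinitesimal automorphism of the Hopf bundle is a pair $(X,a)$, where $X$ is its projection to $S^2$ and $a$ is its pairing with $\mathcal A_0$. Once each fibre is identified with the standard one, the solution is described by three objects:

- the metric $G$;
- the pairs $B_\mu=(X_\mu,a_\mu)$ such that $\partial_\mu-B_\mu$ is the $\mathcal A$-horizontal lift of $e_\mu$;
- the triple $\phi=(\sigma,\chi,\alpha)$, where $\gamma=(1+\sigma)\gamma_0+\chi$, $\chi$ is trace-free, and $\alpha=\mathcal A|_{\rm fibre}-\mathcal A_0$.

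Until the end of Section 3, the operators $\nabla,\Delta,\operatorname{div},\operatorname{curl}$ act on $(S^2,\gamma_0)$. Later they carry a subscript $y$. Put $JX=i_X\epsilon$ and $\mathcal SX=\mathcal L_X\gamma_0-(\operatorname{div}X)\gamma_0$. The infinitesimal action of automorphisms on the vacuum fibre is
$$R(X,a)=(\operatorname{div}X,\ \mathcal SX,\ JX+\nabla a).$$
Its kernel is $\mathfrak u(2)$, the Lie algebra of the group $U(2)$ preserving $(\gamma_0,\mathcal A_0)$. We use the squared norms
$$\int|X|^2+2a^2,\qquad \int\sigma^2+\tfrac14|\chi|^2+|\alpha|^2.\tag{2.3}$$
Let $\mathcal P_0$ be the orthogonal projection onto $\ker R$.

**Lemma 2.1.** *A fibre that is $C^3$-close to the vacuum fibre can be identified with the standard one so that $\phi$ is small and $R^*\phi=0$. The identification is locally unique up to $U(2)$ and depends smoothly on parameters. In this gauge,*
$$\|\phi\|_{H^{l+2}}\lesssim\|K_\gamma-1\|_{H^l}+\|b-1\|_{H^{l+1}}+\|\phi\|_{L^2}.$$

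*Proof.* This is the slice construction of [Eb]. Pulled back by the unknown automorphism $\psi$, the condition $R^*\phi=0$ is a quasilinear elliptic equation for $\psi$, with linearization $\pm R^*R$. The implicit function theorem solves it modulo $\ker R$. The remaining error lies in $\psi_*\ker R$ and is orthogonal to $\ker R$, so it vanishes.

The gauge condition reads $\operatorname{div}\alpha=0$ and $\nabla\sigma+\frac12\operatorname{div}\chi+J\alpha=0$. The linearizations of $K_\gamma$ and $b$ are $\frac12\operatorname{div}\operatorname{div}\chi-\frac12\Delta\sigma-\sigma$ and $\operatorname{curl}\alpha-\sigma$. These determine $\Delta\sigma$, $\operatorname{div}\chi$, $\operatorname{div}\alpha$ and $\operatorname{curl}\alpha$ up to lower-order terms. Elliptic regularity gives the estimate. $\square$

We work in this gauge. Under the residual $x$-dependent $U(2)$ transformations, $A=\mathcal P_0B$ is a connection and $W=B-A$ is a tensor. Let $D$ and $F$ be the covariant derivative and curvature of $A$. From Section 4 on, $\nabla$ also includes $A$. Since $U(2)$ acts by rotations, $D$ commutes with derivatives on $S^2$ and is a metric connection on every $H^l(S^2)$.

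Let $\mathfrak g=\sqrt{|\det G|}\,(\mathrm{vol}_\gamma/\epsilon)\,G^{-1}$, and denote its mean over $S^2$ by $\overline{\mathfrak g}$. Define $h$, a metric $G_0$, and $v$ by
$$\overline{\mathfrak g}=\eta^{-1}-h=\sqrt{|\det G_0|}\,G_0^{-1},\qquad v=\Big(\frac{\mathfrak g-\overline{\mathfrak g}}{\sqrt{|\det G_0|}},\ W,\ \phi\Big).$$
The fields $h_1=h-h_b$, $F$ and $v$ vanish for $q\le1$. Writing (2.2) in divergence form and averaging over $S^2$ gives
$$\partial_\mu h_1^{\mu\nu}=\Big(1-\overline{\sqrt{|\det G|}\,\mathrm{vol}_\gamma/\epsilon}\Big)f^\nu.\tag{2.4}$$

## 3. The spectrum on the sphere

In this section we linearize (1.1) at the vacuum without fixing a gauge. The masses we find are those of [RSS]. We also need the fact that they are eigenvalues of self-adjoint *differential* operators.

Write $G=\eta+\kappa$ and put $\beta=\operatorname{curl}\alpha-\sigma$. Define
$$\Gamma_\mu=\partial^\nu\kappa_{\mu\nu}+\operatorname{div}X_\mu-\partial_\mu(\tfrac12\operatorname{tr}\kappa+\sigma),\qquad \Gamma'=\partial^\mu X_\mu+\operatorname{div}\chi-\tfrac12\nabla\operatorname{tr}\kappa.$$
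Thus $\Gamma^\nu$ is the linearization of $-\Box_gx^\nu$. With $\Box=\partial^\mu\partial_\mu$, the usual formula for the variation of the Ricci tensor and the linearized Maxwell equations give
$$
\begin{aligned}
(\Box+\Delta)\kappa_{\mu\nu}&=2\partial_{(\mu}\Gamma_{\nu)}+\beta\eta_{\mu\nu},\\
(\Box+\Delta-1)X_\mu&=\partial_\mu\Gamma'+\nabla\Gamma_\mu+2J(\partial_\mu\alpha-\nabla a_\mu),\\
(\Box+\Delta+2)\sigma&=\operatorname{div}\Gamma'-3\beta,\\
(\Box+\Delta-2)\chi&=\mathcal S\Gamma',\\
(\Box+\Delta)a_\mu&=\partial_\mu(\partial^\nu a_\nu+\operatorname{div}\alpha)+\operatorname{curl}X_\mu,\\
\partial^\mu(\partial_\mu\alpha-JX_\mu-\nabla a_\mu)&=-J\nabla(\beta+\tfrac12\operatorname{tr}\kappa).
\end{aligned}\tag{3.1}
$$
Set $\tilde\kappa=\kappa+\sigma\eta$ and $\mathsf C=(\mathsf C',\mathsf C'')=(\Gamma'+2J\alpha,\ \partial^\nu a_\nu+\operatorname{div}\alpha)$. Using $\operatorname{div}J=-\operatorname{curl}$ and $\nabla\operatorname{div}+J\nabla\operatorname{curl}=\Delta-1$, we rearrange (3.1) as
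$$
\begin{aligned}
(\Box+\Delta)\tilde\kappa_{\mu\nu}&=2\partial_{(\mu}\Gamma_{\nu)}+\eta_{\mu\nu}\operatorname{div}\mathsf C',\\
(\Box-L_1)B_\mu&=\partial_\mu\mathsf C+(\nabla\Gamma_\mu,0),\\
(\Box-L_0)\phi&=R\mathsf C.
\end{aligned}\tag{3.2}
$$
Here, with $\zeta=J\alpha$ in place of $\alpha$,
$$
\begin{aligned}
L_1(X,a)&=\big((1-\Delta)X-2J\nabla a,\ -\Delta a+\operatorname{curl}X\big),\\
L_0(\sigma,\chi,\zeta)&=\big((1-\Delta)\sigma+\operatorname{div}\zeta,\ (2-\Delta)\chi-2\mathcal S\zeta,\ (3-\Delta)\zeta+\operatorname{div}\chi-\nabla\sigma\big).
\end{aligned}
$$
Let $L=(-\Delta)\oplus L_1\oplus L_0$. It is elliptic, and self-adjoint for (2.3). The same is true of the operator $L_\gamma$ defined by these formulas from any metric $\gamma$.

**Proposition 3.1.** *We have $L_0>0$, $L_1\ge0$, $\ker L_1=\ker R$, and $L_0R=RL_1$. Distinct positive eigenvalues $\mu,\mu'$ of $L^{1/2}$ satisfy $|\mu-\mu'|\gtrsim(\mu+\mu')^{-7}$.*

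*Proof.* Let $-\Delta Y=\lambda Y$, with $\lambda=\ell(\ell+1)$. Then $\Delta\nabla Y=(1-\lambda)\nabla Y$, $\Delta\mathcal S\nabla Y=(4-\lambda)\mathcal S\nabla Y$ and $\operatorname{div}\mathcal S\nabla Y=(2-\lambda)\nabla Y$. The same identities hold with $J\nabla Y$ in place of $\nabla Y$.

The operator $L_1$ equals $\lambda$ on $(\nabla Y,0)$. It has eigenvalues $\lambda\pm\sqrt{2\lambda}$ on the span of $(J\nabla Y,0)$ and $(0,Y)$. Its kernel is spanned by $(0,1)$ and by $(J\nabla Y,Y)$ for $\ell=1$, and this is $\ker R$.

In the bases $(Y,\nabla Y,\mathcal S\nabla Y)$ and $(J\nabla Y,\mathcal SJ\nabla Y)$, the matrices of $L_0-\lambda$ are
$$\begin{pmatrix}1&-\lambda&0\\-1&2&2-\lambda\\0&-2&-2\end{pmatrix},\qquad\begin{pmatrix}2&2-\lambda\\-2&-2\end{pmatrix}.$$
For $\ell\ge2$, the eigenvalues of $L_0$ are therefore $\lambda$, $\lambda+\frac12(1\pm\sqrt{1+12\lambda})$ and $\lambda\pm\sqrt{2\lambda}$. All are positive. For $\ell=1$ the last vector of each basis vanishes, and the eigenvalues are $2,5,4$. For $\ell=0$ the eigenvalue is $1$.

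If $\xi$ is independent of $x$, then $\phi=R\xi$, $B=0$, $\kappa=0$ is a pure gauge solution with $\mathsf C=-L_1\xi$. Thus (3.2) gives $L_0R=RL_1$.

Each eigenvalue $\mu^2$ is an algebraic integer of degree at most two, with conjugates $O(\mu^2)$. So $\mu^2-\mu'^2$ is a nonzero algebraic integer of degree at most four. Its norm is a nonzero integer, which gives the gap. $\square$

We record two consequences. Denote by $E$ the linearized field equations, that is, the differences of the two sides in (3.2).

**Corollary 3.2.**

(a) *If $R^*\phi=0$, then each of*
$$\Box h^{\mu\nu}-2\partial^{(\mu}\overline\Gamma{}^{\nu)}+\eta^{\mu\nu}\partial_\lambda\overline\Gamma{}^\lambda,\qquad \partial^\mu F_{\mu\nu},\qquad(\Box-L)v$$
*is a linear operator applied to $(E,\Gamma-\overline\Gamma)$. These operators are differential in $x$, of finite order on $S^2$, and Lorentz and $U(2)$ equivariant.*

(b) *In any gauge, let*
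$$\Phi=\big(\partial_\mu\tilde\kappa-\eta\operatorname{div}X_\mu,\ \ \partial_\mu B_\nu-\partial_\nu B_\mu,\ \ \partial_\mu\phi-RB_\mu\big).$$
*Then $(\Box-L)\Phi$ is a first-order differential operator applied to $(E,\partial\Gamma,\nabla\Gamma)$.*

*Proof.* (a) The operator $L_0$ preserves $\ker R^*$. Projecting the last equation of (3.2) onto the range of $R$ therefore expresses $(1-\mathcal P_0)\mathsf C$ through $E$. This also determines $\operatorname{div}\mathsf C'$. Integration by parts shows that $\mathcal P_0\mathsf C=\partial^\mu A_\mu$. Now split the first two equations into their zero and nonzero modes.

(b) Differentiate (3.2). The terms containing $\mathsf C$ cancel. For the third component this uses $L_0R=RL_1$. For the first it uses the divergence of the equation for $X_\mu$, which is $(\Box+\Delta)\operatorname{div}X_\mu=\partial_\mu\operatorname{div}\mathsf C'+\Delta\Gamma_\mu$. $\square$

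## 4. Linear estimates

We work on $\mathbb R_\tau\times\mathbb H^3$ with the metric $s^{-2}\eta$, and in this section norms refer to that product. Put $P=D_\tau^2-\Delta-1$. For the trivial connection, $P(su)=-s^3\Box u$. Unknowns and sources are supported in $q\ge1$ and vanish near $s=4$.

### 4.1. Integrals over light cones

Parametrize the backward light cone of a point $p$ by the hyperbolic distance $d$ and the direction $\omega$, so that $\tau=\tau_p-d$. Let $d\omega$ have total mass one. For $w\ge0$ put
$$\mathcal K[w](p)=\int_0^\infty\cosh d\int w\,\mathbf 1_{q\ge1}\,d\omega\,dd.$$
The following bounds are of the type introduced by John [Jo].

**Lemma 4.1.** *In the region $q\ge1$,*

1. $\mathcal K[q^ae^{-5\rho/4}]\lesssim q^ae^{-\rho}$ *for $0\le a\le1$;*
2. $\mathcal K[q^{-1/2}e^{-\rho}]\lesssim(1+\rho)e^{-\rho}$*;*
3. $\mathcal K[s^a(1+\rho)e^{-\rho}]\lesssim s^a(1+\rho)e^{-\rho}$ *for $a=1,2$.*

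*Proof.* The part $d\le1$ is bounded by the weight at $p$. For $d\ge1$ use $\cosh d\approx\sinh d$ and
$$\int w\,d\omega=\frac1{2\sinh d\,\sinh\rho_p}\int_{|d-\rho_p|}^{d+\rho_p}w\sinh\rho\,d\rho.$$
On the cone, $q=e^{\tau_p-d-\rho}\le q_p$. For fixed $\rho$, the variable $d$ ranges over an interval of length $2\min(\rho,\rho_p)$. This gives (1). For fixed $d+\rho$, the variable $d-\rho$ ranges over $[-\rho_p,\rho_p]$. This gives (2). In (3) the integral is bounded by a multiple of
$$\frac{s_p^a}{\sinh\rho_p}\int_0^\infty e^{-d}(1+d+\rho_p)\min(d,\rho_p)\,dd.\qquad\square$$

### 4.2. A covariant Kirchhoff formula

Assume that the curvature and current of $A$ satisfy
$$|F|+|D^\mu F_{\mu\nu}|\le\varepsilon'e^{-\rho},\qquad0\le\varepsilon'\le1.\tag{4.1}$$
For a section $u$ of the complexified adjoint bundle, let $I_p[u]=\iint u\sinh d\,d\omega\,dd$. Here $u$ is parallel transported to $p$ along the generators of the cone.

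**Proposition 4.2.** *We have*
$$|\psi(p)-I_p[P\psi]|\lesssim\varepsilon'\,\mathcal K[e^{-\rho/2}|\psi|](p).\tag{4.2}$$
*Moreover, for sections $u$, vector fields $U$ with values in the bundle, and $i\le2$,*
$$|I_p[D_\tau^iu]|\lesssim|u(p)|+\mathcal K[|\nabla^{\le i}u|],\qquad|I_p[\operatorname{div}U]|\lesssim\mathcal K[|U|+|D_\tau U|].\tag{4.3}$$

*Proof.* Let $\ell=\partial_d-\partial_\tau$, and use the gauge in which $A_\ell=0$ on the cone. A subscript $\top$ denotes components or operators tangent to the spheres $d=\text{const}$. Put $\tilde\psi=\psi\sinh d$. Then
$$-\partial_\ell(D_\tau+D_d)\tilde\psi=\sinh d\,\big(P\psi+\Delta_\top\psi+O(|F||\psi|)\big).$$
The left side integrates over the cone to $\psi(p)$. Integration by parts on each sphere gives
$$\Big|\int\Delta_\top\psi\,d\omega\Big|\lesssim\int\big(|\operatorname{div}_\top A_\top|+|A_\top|^2\big)|\psi|\,d\omega.$$

In angular coordinates, $\partial_\ell A_\omega=F_{\ell\omega}$. Take the angular divergence of this identity. By the $\ell$ component of the Yang–Mills equation, the covariant angular divergence of $F_{\ell\top}$ is the sum, up to signs, of a component of the current and $\sinh^{-2}d\;\partial_\ell(F_{\tau d}\sinh^2d)$. Integrating along generators gives
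$$|A_\top|\lesssim\int_0^d\frac{\sinh d'}{\sinh d}|F|\,dd',$$
$$|\operatorname{div}_\top A_\top|\lesssim|F|+\int_0^d\frac{\sinh^2d'}{\sinh^2d}\big(|D^\mu F_{\mu\nu}|+|A_\top||F|\big)\,dd'.$$
Now $\sinh d'/\sinh d\le e^{-(d-d')}$, and $\rho$ changes by at most $d-d'$. Both quantities are therefore $O(\varepsilon'e^{-\rho/2})$. This proves (4.2).

For the first bound in (4.3), write $D_\tau=D_d-D_\ell$ and $D_\tau^2=D_d^2-2D_\ell D_d+D_\ell^2+O(F)$. Then integrate $D_\ell$ by parts. The only boundary term is $u(p)$. For the second bound, write
$$\operatorname{div}U=(D_\ell+D_\tau)U_d+2U_d\coth d+\operatorname{div}_\top U_\top,$$
and integrate by parts along the generators and the spheres. $\square$

**Corollary 4.3.** *Let $\mathcal K[w]\lesssim w'$ be one of the estimates of Lemma 4.1. Suppose that the connection is trivial, that $P\psi=S_0+\partial_\tau S_1$, and that $|\nabla^{\le l+4}S_j|\le w$. Then $|\nabla^{\le l}(\psi,\partial_\tau\psi)|\lesssim w'$.*

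*Proof.* Apply Proposition 4.2 to $\Delta^j\psi$ and $\partial_\tau\Delta^j\psi$ for $2j\le l+2$. Then use interior elliptic regularity on unit balls. $\square$

### 4.3. Maxwell fields

**Proposition 4.4.** *Assume (4.1). Let $\Omega$ be a vector field on $\mathbb H^3$ with values in the complexified adjoint bundle, satisfying*
$$D_\tau\Omega=i\operatorname{curl}\Omega+j,\qquad\operatorname{div}\Omega=\varrho.$$
*Suppose that $(\varrho,j)=S_0+S_1+D_\tau S_2$, where*
$$|S_0|+|D_\tau S_0|+|\nabla^{\le2}S_1|+|\nabla^{\le2}S_2|\le w.$$
*Then $|\Omega|\lesssim w+\mathcal K[w+\varepsilon'e^{-\rho/2}|\Omega|]$.*

Note that no spatial derivative of $S_0$ is required.

*Proof.* The equation $\nabla_aY_b=i\epsilon_{abc}Y_c$ is integrable on $\mathbb H^3$, so $Y(p)$ can be any unit vector. Its solutions satisfy $|Y|\le e^d$ and $\Delta Y=2Y$. Hence $\tilde Y=e^{\tau-\tau_p}Y$ and its derivatives are bounded on the backward cone of $p$.

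Since $\operatorname{curl}^2=\nabla\operatorname{div}-\Delta-2+O(F)$, we have
$$D_\tau^2\Omega=(\Delta+2)\Omega+D_\tau j+i\operatorname{curl}j-\nabla\varrho+O(|F||\Omega|).$$
Also $\nabla_aY_b\nabla_a\Omega_b=Y\cdot(D_\tau\Omega-j)$. Combining these identities gives
$$P(\tilde Y\cdot\Omega)=\tilde Y\cdot\big(D_\tau j+2j+i\operatorname{curl}j-\nabla\varrho+O(|F||\Omega|)\big).$$
Apply (4.2). The spatial derivatives of $S_0$ enter as a divergence plus undifferentiated terms, so the second bound in (4.3) controls them. The first bound in (4.3) controls the terms containing $S_1$ and $S_2$. $\square$

## 5. Analysis of the nonlinearity

### 5.1. The four-dimensional system

For an absolute integer $c\ge4$, let $w=(w_0,w_+)$, where $w_0=D^{\le c}(\partial h,F)$ and $w_+=D^{\le c}v$. In $|w|$ we measure $w_+$ in $H^{2c}(S^2)$.

**Proposition 5.1.** *If $c$ is large enough, then in the gauge of Section 2*
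$$G_0^{\alpha\beta}\partial_\alpha\partial_\beta h=\mathsf l(h)\partial f+Q_1(h,w),\tag{5.1}$$
$$G_0^{\alpha\beta}D_\alpha F_{\beta\nu}=Q_2(h,w)_\nu,\qquad D_{[\lambda}F_{\mu\nu]}=0,\tag{5.2}$$
$$G_0^{\alpha\beta}D_\alpha D_\beta v-Lv=Q_3(h,w).\tag{5.3}$$
*The operator $L$ is strictly positive on the space in which $v$ takes values. The maps $\mathsf l$ and $Q_i$ are smooth near zero and are Lorentz and $U(2)$ equivariant. The map $Q_3$ loses at most $c$ derivatives on $S^2$. For every small $h$, each $Q_i$ vanishes to second order at $w=0$. When $w_+=0$, the map $Q_1$ is a quadratic form in $(\partial h,F)$ with coefficients depending on $h$.*

*Proof.* In the identities of Corollary 3.2(a), replace $\partial$ by $D$ and $\eta$ by $G_0$. Replace $E$ by the corresponding components of (1.1) in the frame $(e_\mu,\partial_y)$, and $\Gamma^\nu$ by $-\Box_gx^\nu$. In the identity for $h$, insert the factor $\sqrt{|\det G_0|}$ that makes both sides densities. Define $Q_i$ as the difference of the two sides.

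These differences are built from differential expressions and fixed operators on $S^2$. So they are smooth maps between Sobolev spaces, with a fixed loss. They are covariant under $x$-dependent $U(2)$ transformations. Evaluating them in the radial gauge at a point shows that $A$ enters only through $D$ and $F$.

They are also covariant under affine changes of $x$, and such a change makes $h=0$ at any given point. There Corollary 3.2(a) says that their constant and linear parts vanish. For a solution, $E=0$ and $\Gamma=-f$ is independent of $y$. This gives (5.1)–(5.3).

Finally, suppose $v=0$. The components of (1.1) used in (5.1) then consist of $\mathrm{Ric}(G_0)$ and terms quadratic in $F$, and $\Gamma=-\Box_{G_0}x$. The last assertion is the usual expression of the Ricci tensor in generalized wave coordinates. $\square$

### 5.2. Gauge-invariant equations

The system (5.1)–(5.3) loses derivatives. We now derive one that does not, and that needs no identification of the fibres.

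Let $\mathcal D_\mu$ be the Lie derivative along $e_\mu$, acting on tensors tangent to the spheres. Greek indices are treated as labels. Let $\mathcal D=(\mathcal D_\mu,\nabla_y)$, where here $\nabla_y$ is the Levi-Civita derivative of $\gamma$. Define
$$\Phi=\Big(\mathcal D_\mu G+\tfrac12(\operatorname{tr}_\gamma\mathcal D_\mu\gamma)G,\ \ \big(-[e_\mu,e_\nu],\mathcal F(e_\mu,e_\nu)\big),\ \ \big(\mathcal D_\mu\gamma,\ i_{e_\mu}\mathcal F|_{\rm fibre}\big)\Big)$$
and $\Psi=(\Phi,\nabla_yG,b-1)$. The linearization of $\Phi$ is the quantity in Corollary 3.2(b). Note that $\mathcal D_\mu G$ and $\mathcal D_\mu\gamma$ are linear in $\Phi$.

We write $\mathrm{Lin}(\cdots)$ for a linear expression whose coefficients are universal smooth functions of $(G,\Psi)$.

**Proposition 5.2.** *A solution of (1.1) and (2.2) satisfies*
$$G^{\alpha\beta}\mathcal D_\alpha\mathcal D_\beta\Phi-L_\gamma\Phi=\mathrm{Lin}(\Psi\otimes\Psi,\ \Psi\otimes\mathcal D\Psi,\ \partial^2f),\tag{5.4}$$
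$$(K_\gamma-1,\ \nabla_yb,\ \Delta_yG)=\mathrm{Lin}(\Psi,\mathcal D\Phi,\partial f),\qquad\mathcal D_\mu(b,\nabla_yG)=\mathrm{Lin}(\Psi,\nabla_y\Phi).\tag{5.5}$$

*Proof.* All the expressions are invariant, so we may choose a gauge adapted to a point $(x_0,y_0)$. Make $G=\eta$ there by a linear change of $x$. Near $y_0$, identify the fibre over $x_0$ with the standard one by exponential maps and radial parallel transport. Extend the identification by horizontal transport along rays from $x_0$.

Then $u=(G-\eta,B,\phi)$ vanishes at the point. By the standard expansions in normal coordinates and radial gauge, its first derivatives there are linear in $\Psi$. Its second derivatives are $\mathrm{Lin}(\Psi,\mathcal D\Psi,K_\gamma-1)$.

The field equations are polynomials in the derivatives of $u$ in which each monomial has total order at most two. At our point they therefore equal their linearizations (3.1) plus terms quadratic in $\Psi$. The first and last equations of (3.1) give $\Delta_yG$ and $\nabla_yb$. The third gives $K_\gamma$, because at the linear level it reads
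$$2(K_\gamma-1)=\partial^\mu(\partial_\mu\sigma-\operatorname{div}_yX_\mu)+\tfrac12\Delta_y\operatorname{tr}\kappa+3\beta.$$
The second relation in (5.5) follows from $d\mathcal F=0$ and $\mathcal D_\mu\nabla_yG=\nabla_y\mathcal D_\mu G$.

For (5.4), take the operator of Corollary 3.2(b), write it using $G$, $\gamma$ and $\mathcal D$, and apply it to the nonlinear $E$ and $\Gamma$. Subtract the result from the left side of (5.4). The difference has total order at most three in $u$, and its constant and linear parts vanish. At our point it is thus a sum of terms $(\partial u)^2$, $(\partial u)^3$ and $\partial u\,\partial^2u$, with derivatives in all six variables. By (5.5) these have the stated form. Finally, substitute $E=0$ and $\Gamma=-f$. $\square$

Let $\mathbf D=(D_s,s^{-1}\nabla,\nabla_y)$ denote the derivatives of unit physical length in the gauge of Section 2, with $\nabla_y$ taken for $\gamma_0$.

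**Lemma 5.3.** *For each $l$ there is $l'$ with the following property. If $|h|+|w|+|\mathcal D^{\le l'}\Psi|\lesssim\varepsilon$, with $|m|\le\varepsilon$ and $\varepsilon$ small, then $|\mathbf D^{\le l}(\partial h,F,v)|\lesssim\varepsilon$.*

*Proof.* Lemma 2.1 and (5.5) bound the $y$-derivatives of $\phi$. The last component of $\Phi$ equals $D_\mu\phi-\mathcal L_{W_\mu}(\gamma,\mathcal A)$, and $R^*D_\mu\phi=0$. Applying $R^*$ gives an elliptic equation for $W_\mu$. Its operator is a small perturbation of $R^*R$, which is invertible on $(\ker R)^\perp$. This bounds the $y$-derivatives of $W$, and then those of $D\phi$.

Now differentiate these relations, using $D_\mu=\mathcal D_\mu+\mathcal L_{W_\mu}$, and induct on the number of $x$-derivatives. Each step uses finitely many more $y$-derivatives. This bounds all the required derivatives of $W$, $\phi$ and $G$.

The curvature $F+D\wedge W+\frac12[W\wedge W]$ of $B$ is determined by $\alpha$ and the second component of $\Phi$. This bounds the derivatives of $F$. $\square$

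## 6. Proof of Theorem 1.1

Let $\|\cdot\|_n$ be the $H^n(\mathbb H^3)$ norm defined by $\nabla$ at fixed $s$. For $v$ we use $L^2(S^2)$ in the fibre unless stated otherwise.

The constants are chosen in the following order:

1. large absolute constants $\Lambda$ and $k$;
2. a small $\delta>0$;
3. a large $N$, with $\theta=1/(100N)$;
4. a large $k'$, and then a large $M$;
5. a small $\varepsilon$, with $s_*=\varepsilon^{-8N}$.

Taking $\varepsilon$ small is no loss. By Cauchy stability we can choose $n_0$ depending on $M$, and then $\varepsilon_0$, so that $|m|$ and all the norms used below are at most $\varepsilon^2s_*^{-10}$ for $4\le s\le s_*$. The estimates below therefore need proof only for $s\ge s_*$. In that range a factor $s^{-1/(8N)}$ is bounded by $\varepsilon$.

When applying Section 4 we cut off near $s=4$. This adds compactly supported sources of size $O(\varepsilon^2)$.

The bootstrap assumptions on $4\le s\le s_1$ are the following, with the pointwise ones imposed where $q\ge1$:
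$$|w|\le\varepsilon s^{-5/4},\tag{6.1a}$$
$$|v|\le\varepsilon s^{-3/2}e^{-2\rho},\tag{6.1b}$$
$$|F|\le\varepsilon s^{-2}e^{-\rho},\tag{6.1c}$$
$$|h|_*+|\nabla h|_*+|\partial_\tau h|_*\le\varepsilon s^{-1}(1+\rho)e^{-\rho},\tag{6.1d}$$
$$\|v\|_N\le\varepsilon s^\Lambda,\qquad\|(\partial h,F)\|_N\le\varepsilon s^{\Lambda'},\qquad\Lambda'=\Lambda-\tfrac12+\tfrac1{4N}.\tag{6.1e}$$

**Proposition 6.1.** *If (6.1) holds on $[4,s_1]$ with $s_1\ge s_*$, then it holds there with $\varepsilon/2$ in place of $\varepsilon$.*

Lemmas 6.2–6.7 prove this. We use the interpolation and product inequalities for metric connections [Ha, §12], in particular
$$\|\nabla^iu\,\nabla^{n-i}u'\|_0\lesssim|u|_\infty\|u'\|_n+\|u\|_n|u'|_\infty,\tag{6.2}$$
and its version for several factors. They are proved by integration by parts, so they hold for Hilbert bundles with constants independent of the connection. The same is true of the Sobolev inequality, by Kato's inequality. It is also true of interpolation between sup norms with weights $e^{a\rho}$, by restriction to geodesics.

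### 6.1. Derivatives of unit length

**Lemma 6.2.** *If $M$ is large in terms of $k'$, then $|\mathbf D^{\le k'}(\partial h,F,v)|\lesssim\varepsilon$.*

*Proof.* By (6.1), we have $|\Psi|+|\mathcal D\Psi|\lesssim\varepsilon s^{-5/4}$ and $|G-\eta|\lesssim\varepsilon s^{-1}$. The set $q\ge1$ has hyperbolic volume $O(s^2)$, and the exterior is explicit. So $\Psi$ and $G-\eta$ are $O(\varepsilon)$ in $L^2$.

Convert Greek indices to unit frames as in Section 2.2. Let $\mathcal D_H$ be the resulting horizontal derivative along $\mathbb H^3$, and put $\mathbf d=(s^{-1}\mathcal D_H,\nabla_y)$. Let $\|\cdot\|_{(n)}$ be the Sobolev norm on the slice defined by $\mathbf d$ and $\gamma$. The connection $\mathbf d$ is metric up to $O(\Psi)$, so (6.2) holds for it uniformly. Take $M$ even and set
$$\mathcal N=\|\Psi\|_{(M+1)}+\|\mathcal D_s\Psi\|_{(M)}+\varepsilon.$$

Divide (5.4) by $\mathsf n^2=-G^{-1}(ds,ds)$. Its operator becomes, up to sign,
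$$\mathcal D_s^2-2s^{-1}\mathsf b\cdot\mathcal D_H\mathcal D_s-s^{-2}\mathsf a\cdot\mathcal D_H^2+\mathsf n^{-2}L_\gamma+O(s^{-1})(\mathcal D_s,s^{-1}\mathcal D_H)+O(s^{-2}).$$
Here $\mathsf n-1$, $\mathsf b$ and $\mathsf a-\mathrm{Id}$ are smooth functions of $G-\eta$ that vanish at zero. For $j+2l\le M$, put $U=\mathcal D_H^jL_\gamma^l\Phi$ and
$$E_{jl}=s^{-2j}\int|\mathcal D_sU|^2+s^{-2}\mathsf a(\mathcal D_HU,\mathcal D_HU)+\langle L_\gamma\mathsf n^{-1}U,\mathsf n^{-1}U\rangle.$$

*Commutators.* Apart from the curvature of $\mathbb H^3$, the commutators that occur have the schematic forms
$$[\mathcal D_\mu,\mathcal D_\nu]=\Phi\nabla_y+\nabla_y\Phi,\qquad[\mathcal D_\mu,\nabla_y]=\nabla_y\Phi,\qquad[\mathcal D_\mu,L_\gamma]=\sum_{i+i'\le2}(\nabla_y^i\Phi)\nabla_y^{i'}.$$
A unit derivative of $\mathsf n$, $\mathsf a$ or $\mathsf b$ is linear in $\Psi$ and $s^{-1}(G-\eta)$. The curvature of $\mathbb H^3$ contributes terms with a factor $s^{-2}$. The curvature of the sphere gives no linear error, because we commute with powers of $L_\gamma$ itself.

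Every other error is a product of at least two small factors. It contains at most $M+1$ derivatives of $\Psi$, of which at most one is $\mathcal D_s$. The same holds for the differentiated right side of (5.4), apart from the explicit term in $f$. By (6.2), all these terms, multiplied by $s^{-j}$, are $O(s^{-5/4}\mathcal N)$ in $L^2$.

*Coercivity.* Gårding's inequality on the spheres and interpolation show that the $E_{jl}$ control $\|\Phi\|_{(M+1)}+\|\mathcal D_s\Phi\|_{(M)}$ up to lower-order norms. The relations (5.5), with the elliptic estimate for $\Delta_y$, give the same control of $b-1$ and $\nabla_yG$. The lower-order norms interpolate with the $L^2$ bounds above. Hence, for large $C_M$,
$$\mathcal E=\sum E_{jl}+C_M\varepsilon^2\approx\mathcal N^2.$$

*Growth.* Since $L\ge0$, (6.1a) implies $L_\gamma\ge-C\varepsilon s^{-5/4}$. The first two terms of $E_{jl}$ are therefore bounded by $E_{jl}+C_Ms^{-5/4}\mathcal E$.

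In the energy identity, the terms with coefficient $O(s^{-1})$ involve only these two terms, and they have absolute constants. Differentiating the weight $s^{-2j}$ gives a favorable sign, up to the same error. Thus
$$\mathcal E'\le(2\Lambda_0s^{-1}+C_Ms^{-5/4})\,\mathcal E,$$
with $\Lambda_0$ **independent of $M$**. It follows that $\mathcal N\lesssim\varepsilon s^{\Lambda_0}$.

Sobolev embedding gives $|\mathbf d^{\le M-4}(\Psi,\mathcal D_s\Psi)|\lesssim\varepsilon s^{\Lambda_0+2}$. Interpolate this with the bound $\varepsilon s^{-5/4}$. For large $M$, any prescribed number of $\mathbf d$-derivatives is then $O(\varepsilon)$. Equations (5.4) and (5.5) give the same bound for higher $s$-derivatives. Now apply Lemma 5.3. $\square$

The next lemma says that $\nabla$ costs a small power of $s$, and that $\mathbf D$ costs a much smaller one, even at top order.

**Lemma 6.3.** *For $i,j\le k$ and $q\ge1$,*
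$$
\begin{gathered}
|\nabla^i\mathbf D^jv|\lesssim\varepsilon s^{-3/2+\delta}e^{-2\rho},\qquad|\nabla^i\mathbf D^j(\partial h,F)|\lesssim\varepsilon s^{-2+\delta}e^{-\rho},\\
|\nabla^i(h,\partial_\tau h)|_*\lesssim\varepsilon s^{-1+\delta}e^{-\rho}.
\end{gathered}\tag{6.3}
$$
*For $i=0$ one can replace $\delta$ by $\theta$. For $n\le N$ and $j\le k$,*
$$s^{-\Lambda}\|\mathbf D^jv\|_n+s^{-\Lambda'}\|\mathbf D^j(\partial h,F)\|_n\lesssim\varepsilon s^{\theta-(N-n)/N}.\tag{6.4}$$

*Proof.* First let $j=0$. Sobolev embedding and (6.1e) bound $N-2$ derivatives of each field by $\varepsilon s^{\Lambda+3}$. Interpolation with (6.1b–d) loses at most $s^{k(\Lambda+8)/(N-2)}$, where we used $e^\rho\le s$. This is less than $s^{\delta/2}$ for large $N$. For $h$ we apply the argument to $h_1$, since $h_b$ is explicit. Similarly, (6.4) follows by interpolating (6.1e) with the $O(\varepsilon)$ bound in $L^2$.

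Next let $u$ be one of $v,\partial h,F$, and let $n\le N$. By Lemma 6.2, the first $k'-N$ unit derivatives of $\nabla^nu$ are $O(\varepsilon s^{N+1})$, both pointwise and in $L^2$. Interpolate on $S^2$, on $\mathbb H^3$, and on $s$-intervals of length one. Each of the first $k$ unit derivatives then costs at most $s^{C_N/k'}$, which is as small a power as we wish.

Moving $\mathbf D$ past $\nabla^n$ produces terms $s\,\nabla^aF\,\nabla^{n-1-a}\nabla_y^{\le1}u$, and terms with a factor $s^{-1}$. By (6.2) and the bounds already obtained, these are smaller than the main term. Induction on $j$, with the $y$-derivatives treated first, completes the proof. $\square$

In particular $|w|\lesssim\varepsilon s^{-3/2+\theta}$. This improves (6.1a).

### 6.2. Energy estimates

**Lemma 6.4.** *We have $\|v\|_N\lesssim\varepsilon^2s^\Lambda$ and $\|(\partial h,F)\|_N\lesssim\varepsilon^2s^{\Lambda'}$.*

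*Proof.* Write (5.1)–(5.3) in unit frames and commute with $\nabla^n$, for $n\le N$. Use the wave, Maxwell and Klein–Gordon energies of $G_0$ with multiplier $\partial_s$. Add $s^{-2}\|\nabla^nh\|_0^2$ to the wave energy. The operator $L$ commutes with $\nabla$ and is strictly positive. Each energy satisfies
$$\frac d{ds}E^{1/2}\le\Lambda_1s^{-1}E^{1/2}+C\|\text{source}\|_0,$$
with $\Lambda_1$ absolute. We choose $\Lambda\ge\Lambda_1+2$.

By (6.4),
$$\|h\|_N\lesssim s\|\partial h\|_{N-1}+\|h\|_0\lesssim\varepsilon s^{\Lambda'+1-1/N+\theta}.$$
Let $u$ denote $\mathbf D^{\le2}v$ in the case of (5.3), and $\mathbf D^{\le1}(\partial h,F)$ in the other two cases. Commutators arise from the curvature of $\mathbb H^3$, from $G_0$, and from $F$. By (6.2) they are bounded by
$$\big(s^{-1}+|\nabla h|_\infty+s|\mathbf D^{\le1}F|_\infty\big)\|u\|_{N-1}+\big(\|h\|_N+s\|\mathbf D^{\le1}F\|_{N-1}\big)|u|_\infty.$$
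In (5.1) there is also a term $s^{-2}\|h\|_N$. The first bracket is $O(s^{-1+\theta})$, and the second is $O(\varepsilon s^{\Lambda'+1-1/N+\theta})$. So the commutators are
$$O(\varepsilon s^{\Lambda-1-3/(4N)+2\theta})\ \text{ in (5.3)},\qquad O(\varepsilon s^{\Lambda'-1-1/N+2\theta})\ \text{ in (5.1) and (5.2)}.$$

The nonlinearities satisfy
$$\|Q_i\|_N\lesssim|w|_\infty\|w\|_N+|w|_\infty^2\|h\|_N\lesssim\varepsilon^2s^{\Lambda-3/2+2\theta}=\varepsilon^2s^{\Lambda'-1-1/(4N)+2\theta}.$$
The term $\mathsf l(h)\partial f$ is smaller. Thus every source is $O(\varepsilon s^{a-1-1/(8N)})$, where $a=\Lambda$ for $v$ and $a=\Lambda'$ for $h$ and $F$. Integrating from $s_*$ proves the lemma. $\square$

### 6.3. The massive modes and their currents

From now on we work in $q\ge1$. We write $u=\mathcal O(\mathsf w)$ if $|\nabla^iu|\lesssim\mathsf w$ for all $i\le l$, with functions of $y$ measured in $H^l(S^2)$. We write $\mathcal O_C$ for the same bound on Cartesian components.

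The order $l$ starts near $k$ and drops by an absolute amount in each of finitely many steps. This fixes $k$. We then choose $\delta$ so that every exponent $C\delta$ below is less than $1/100$.

Solving (5.1) and (5.2) for the highest $s$-derivatives and using (6.3), we get
$$DF,\ \partial^2h=\mathcal O(\varepsilon s^{-3+C\delta}e^{-\rho}).\tag{6.5}$$
This also holds for the Hessian of each Cartesian component of $h$. Indeed,
$$s^3Q_1=\mathcal O\big(\varepsilon^2s^{C\delta}(e^{-4\rho}+s^{-1}e^{-2\rho})\big),$$
and passing to Cartesian components costs at most $e^{2\rho}$.

Let $Q_i^0$ be the quadratic part of $Q_i$ at $h=0$ and $w_+=0$.

**Lemma 6.5.** *We have $\|v\|_{C^2(S^2)}\lesssim\varepsilon^2s^{-3/2}e^{-2\rho}$. For $i=1,2$ we have $s^3|Q_i|\lesssim\varepsilon^2e^{-2\rho}$ and*
$$s^3Q_i=s^3Q_i^0+T_i+D_\tau\Theta_i+\Theta_i',\qquad\Theta_i,\Theta_i'=\mathcal O(\varepsilon^2s^{-1/3}e^{-3\rho}),\tag{6.6}$$
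*where*
$$|T_i|\lesssim\varepsilon^2e^{-4\rho},\qquad D_\tau T_i=\mathcal O(\varepsilon^2s^{-1/3}e^{-4\rho}),\qquad T_1=\mathcal O(\varepsilon^2e^{-4\rho}).$$

*Proof.* Put $V=s^{3/2}v$ and $\mathsf n^2=-G_0^{-1}(ds,ds)$. By (5.3) and (6.3),
$$\mathsf n^2D_s^2V+LV=\mathcal O(\varepsilon s^{-3/2+C\delta}e^{-2\rho}).$$
Also $\partial_s\mathsf n=\mathcal O(\varepsilon s^{-2+C\delta})$. So the functions $Z_\pm=V\mp i\mathsf nL^{-1/2}D_sV$ satisfy
$$D_sZ_\pm=\pm i\mathsf n^{-1}L^{1/2}Z_\pm+\mathcal O(\varepsilon s^{-3/2+C\delta}e^{-2\rho}).\tag{6.7}$$
Since $\mathsf n$ is independent of $y$, the homogeneous evolution preserves each norm $\|L^{l/2}Z_\pm\|_{L^2(S^2)}$. Integrating along a ray from $s_*$ gives
$$\|Z_\pm\|_{H^l(S^2)}\lesssim\varepsilon^2e^{-2\rho}.\tag{6.8}$$
This proves the first assertion.

Now expand $Q_i$. After multiplication by $s^3$, the products of $w_0$ with $w_+$ and all cubic terms have the size allowed for $\Theta_i'$.

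Consider the part quadratic in $w_+$. Up to errors of the same size, we may drop terms containing $s^{-1}\nabla$, replace $D_s^2$ by $-L$, and replace $\mathsf n$ by $1$. What remains is $s^{-3}\mathfrak B_i(Z,Z)$, where $Z=(Z_+,Z_-)$. The bilinear map $\mathfrak B_i$ is bounded on a fixed Sobolev space, $U(2)$ equivariant, independent of $s$, and parallel on $\mathbb H^3$. Together with (6.8), this gives the bound for $s^3|Q_i|$.

Decompose $Z=\sum Z_\mu$ according to the eigenvalues $\mu$ of $L^{1/2}\oplus(-L^{1/2})$. Set
$$T_i=\sum_\mu\mathfrak B_i(Z_\mu,Z_{-\mu}),\qquad\Theta_i=\frac{\mathsf n}s\sum_{\mu+\mu'\ne0}\frac{\mathfrak B_i(Z_\mu,Z_{\mu'})}{\sqrt{-1}\,(\mu+\mu')}.$$
The eigenvalue count is polynomial, and Proposition 3.1 bounds the reciprocals of the denominators polynomially. So both sums define bounded bilinear maps on a fixed Sobolev space.

By (6.7), $D_\tau\Theta_i=\mathfrak B_i(Z,Z)-T_i+\mathcal O(\varepsilon^2s^{-1+C\delta}e^{-4\rho})$. This proves (6.6). In $D_\tau T_i$ the leading terms of (6.7) cancel, which gives its bound. The bound for $|T_i|$ follows from (6.8).

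Finally, $U(2)$ acts trivially on $T_1$. So $\partial_\tau$ commutes with $\nabla$ on $T_1$, and integration in $\tau$ gives $T_1=\mathcal O(\varepsilon^2e^{-4\rho})$. $\square$

The last step is not available for the charged quantity $T_2$. Proposition 4.4 makes it unnecessary.

### 6.4. The Yang–Mills field

**Lemma 6.6.** *We have $|F|\lesssim\varepsilon^2s^{-2}e^{-\rho}$ and $F=\mathcal O(\varepsilon s^{-2}q^{C\delta}e^{-\rho})$.*

*Proof.* Move $(G_0^{-1}-\eta^{-1})DF$ to the right side of (5.2). Let $\Omega$ be the complex combination of the electric and magnetic fields on $\mathbb R\times\mathbb H^3$, so that $|\Omega|\approx s^2|F|$. By conformal invariance, $\Omega$ satisfies the system of Proposition 4.4. The source is $s^3$ times the new right side.

By (6.3) and (6.5), the contributions of $hDF$ and $Q_2^0$ to this source are $\mathcal O(\varepsilon^2s^{-1+C\delta}e^{-2\rho})$. Lemma 6.5 and (6.1c) then give (4.1) with $\varepsilon'\lesssim\varepsilon$. They also give the hypothesis of Proposition 4.4, with $S_0$ formed from $T_2$ and with weight $C\varepsilon^2e^{-2\rho}$. Hence, by Lemma 4.1(1),
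$$|\Omega|\lesssim\varepsilon^2e^{-2\rho}+\varepsilon^2\mathcal K[e^{-3\rho/2}]\lesssim\varepsilon^2e^{-\rho}.$$

For the derivatives, use the gauge $A_\tau=0$, starting from a small potential supported in $q\ge1$. Then $\partial_\tau A$ is the electric field. Induction on the number of derivatives gives $A=\mathcal O(\varepsilon s^{C\delta}e^{-\rho})$ on $\mathbb H^3$.

Move all terms containing $A$ into the source. We obtain the Maxwell system with trivial connection and source $\mathcal O(\varepsilon^2s^{C\delta}e^{-2\rho})$. This source is $\mathcal O(\varepsilon^2q^{C\delta}e^{-5\rho/4})$. Apply Proposition 4.4 and Lemma 4.1(1) to each $\operatorname{curl}^j\Omega$. Together with the equation for $\operatorname{div}\Omega$, interior elliptic regularity bounds the ordinary derivatives of $\Omega$ by $\varepsilon q^{C\delta}e^{-\rho}$. The covariant derivatives differ from these by $O(\varepsilon^2s^{C\delta}e^{-2\rho})$, which is smaller. $\square$

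### 6.5. The four-dimensional metric

**Lemma 6.7.** *Estimate (6.1d) holds with $C\varepsilon^2$ in place of $\varepsilon$.*

*Proof.* It suffices to estimate $h_1$. We lower indices with $\eta$. Its Cartesian components satisfy $P(sh_1)=-S$, where
$$S=s^3\big(\mathsf l(0)\partial f-\Box h_b\big)+s^3\big(\mathsf l(h)-\mathsf l(0)\big)\partial f-s^3(G_0^{-1}-\eta^{-1})\partial^2h+s^3Q_1.$$
The first term is $\mathcal O(\varepsilon^2)$. It vanishes for $\rho\ge1$, where $h_b$ solves the linearized equations. By (6.5) and Lemma 6.5, $S=S_0+\partial_\tau\Theta_1$ with
$$S_0,\ \Theta_1=\mathcal O\big(\varepsilon^2(e^{-3\rho}+s^{-1+C\delta}e^{-2\rho})\big).\tag{6.9}$$
Both terms are supported in $q\ge1$.

*Step 1: the radiative components.* Put $z^i=x^i/t$ and $h^\flat_{i\nu}=(h_1)_{i\nu}+z^i(h_1)_{0\nu}$. The vectors $\partial_i+z^i\partial_t$ are $\mathcal O(1)$, the vectors $\partial_\nu$ are $\mathcal O(e^\rho)$, and $\nabla z=\mathcal O(e^{-\rho})$.

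The corresponding components of (6.9) are therefore $\mathcal O_C(\varepsilon s^{C\delta}e^{-2\rho})$. By (6.3), so is the commutator $[P,z^i](sh_1)$. Corollary 4.3 with Lemma 4.1(1) gives
$$h^\flat,\ \partial_\tau h^\flat=\mathcal O_C(\varepsilon s^{-1}q^{C\delta}e^{-\rho}).\tag{6.10}$$

*Step 2: the Cartesian components.* By (2.1), (6.5) and Lemma 6.5, $\Theta_1$ and all terms of $S_0$ except $s^3Q_1^0$ are $\mathcal O_C(\varepsilon^2e^{-5\rho/4})$. The components of $s^3Q_1^0$ of weight at most one contribute no more than this.

It remains to treat the component of weight two. The map $Q_1^0$ is a Lorentz equivariant quadratic form in $(\partial h,F)$. By invariance under boosts in the plane of $e_\pm$, the weights of the two factors in each term add up to two. There are two cases.

- One factor is a derivative of $h$ whose two metric indices have weight at least one. By (2.1) and the Cartesian bound in (6.3), this factor gains $e^{-\rho}$. The contribution to $s^3|Q_1^0|_C$ is $O(\varepsilon^2s^{-1+C\delta}e^{-\rho})$.
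- Otherwise both factors have weight exactly one. Each is a component of $F$, or an $e_-$ derivative of $h$ whose metric indices have weight zero. Components of $h_1$ of weight zero are bounded by $|h^\flat|_C+e^{-\rho}|h_1|_C$. So by (6.10) and Lemma 6.6, each factor is $O(\varepsilon s^{-2}q^{C\delta}e^{-\rho})$. The contribution is $O(\varepsilon^2s^{-1}q^{C\delta})$, which is $O(\varepsilon^2q^{-1/2}e^{-\rho})$.

Since $Q_1^0$ has constant Cartesian coefficients, the same argument applies after differentiation. Thus
$$S_0,\ \Theta_1=\mathcal O_C\big(\varepsilon^2(e^{-5\rho/4}+q^{-1/2}e^{-\rho})\big).$$
Corollary 4.3, applied with the sum of the weights in Lemma 4.1(1) and (2), gives
$$h_1,\ \partial_\tau h_1=\mathcal O_C(\varepsilon^2s^{-1}(1+\rho)e^{-\rho}).\tag{6.11}$$

*Step 3: the remaining components.* Put $u_\nu=x^\mu(h_1)_{\mu\nu}$ and $u'=x^\nu u_\nu$. Then
$$\Box u=x\cdot\Box h_1+2\,\partial\cdot h_1,\qquad\Box u'=x\cdot\Box h_1\cdot x+4x\cdot(\partial\cdot h_1)+2\operatorname{tr}h_1.$$
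By (2.4), $\partial\cdot h_1=\mathcal O(\varepsilon^2s^{-3+C\delta}e^{-4\rho})$. Use this together with (6.9) and (6.11). Then $P(su_\nu)$ and $P(su')$ have the form required in Corollary 4.3, with weights $\varepsilon^2se^{-\rho}$ and $\varepsilon^2s^2(1+\rho)e^{-\rho}$ respectively. By Lemma 4.1(3), $u/s$ and $u'/s^2$ satisfy the bound (6.11).

Finally, use the frame formed by $\partial_s=x/s$, $e_-$ and the angular vectors. It is uniformly equivalent to a unit frame, and its last three vectors have bounded Cartesian length. Hence
$$|h_1|\lesssim|h_1|_C+s^{-1}|u|_C+s^{-2}|u'|.$$
The same argument bounds the first derivatives, since differentiating $x/s$ produces only terms $O(|h_1|)$. $\square$

This completes the proof of Proposition 6.1.

### 6.6. Global existence and completeness

Suppose that the solution and the gauge exist, and that (6.1) holds, on a maximal interval $[4,s_1)$ with $s_1<\infty$. By Lemma 6.2, in the gauge $A_s=0$ the fields stay bounded in $C^{k'-2}$ as $s\to s_1$. The slices stay uniformly spacelike on the compact part $q\ge1$, and the exterior is explicit.

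The local existence theorem [CB] therefore extends the solution smoothly past $s_1$. Equation (2.2) and Lemma 2.1 extend the gauge. By Proposition 6.1 and continuity, (6.1) persists beyond $s_1$, which is a contradiction. Thus $s_1=\infty$. Since $e^{-\rho}\approx s/t$, Lemmas 6.5–6.7 give the estimates of Theorem 1.1.

Now consider a future-directed causal geodesic in $s\ge4$. Every component of its tangent in a unit frame is $O(\dot s)$. The Hessians of the functions $x^\mu$ with respect to $g$ are linear in $\Psi$, so they are $O(\varepsilon s^{-5/4})$. The Minkowski Hessian of $s$ is nonpositive. Hence
$$\ddot s\le C\varepsilon s^{-5/4}\dot s^2,$$
and $\dot s$ is bounded above.

So $s$ is bounded on any finite affine interval. Also $q$ is bounded away from zero, because it is nondecreasing in the exterior. The geodesic thus stays in a compact set on such an interval, and by global hyperbolicity it extends.

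An inextendible geodesic that never reaches $s=4$ remains in the Schwarzschild region with $q$ bounded and $r\to\infty$, where it is future complete. Reversing time gives past completeness. Theorem 1.1 is proved. $\square$

## Appendix A. Initial data

We adapt Corvino's construction [Co], using Bogovskii operators as in [MOT]. This appendix is not used in the proof of Theorem 1.1.

Consider data with zero second fundamental form and zero electric field. The constraints reduce to $d\mathcal F=0$ and
$$\mathcal H(g,\mathcal F):=\mathrm{Scal}(g)-1-\tfrac12\mathcal F_{PQ}\mathcal F^{PQ}=0.$$
Let $g_0$ be the product metric on $\mathbb R^3\times S^2$. Call a tensor *even* if it is invariant under the reflection of $\mathbb R^3$ through the origin.

**Proposition A.1.** *Let $\dot g$ and $\dot{\mathcal A}$ be smooth, even and supported in $r\le1$. Suppose that $(\dot g,d\dot{\mathcal A})$ solves the linearized constraint. Then it is tangent to a curve of smooth solutions that are Schwarzschild$\,\times S^2$ for $r\ge1$.*

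*Proof.* The linearization of $\mathcal H$ in the metric is $\operatorname{div}\operatorname{div}\pi$, where $\pi=\dot g-(\operatorname{tr}\dot g)g_0$. The Ricci and Maxwell terms cancel. Let $H^l_0$ denote the even $H^l$ sections supported in $r\le1$.

Cover $\{r\le1\}$ by coordinate patches that are star-shaped with respect to balls. On each patch, the Bogovskii operator is pseudodifferential of order $-1$, preserves support in the closure of the patch, and inverts the flat divergence modulo rank one [CM]. Apply it twice, symmetrize, sum with a partition of unity, and take the even part. This gives an operator $H^l_0\to H^{l+2}_0$ that is a right inverse of $\operatorname{div}\operatorname{div}$ modulo an operator of order $-1$.

The range of $\operatorname{div}\operatorname{div}$ is therefore closed. Its annihilator consists of the even functions with zero Hessian, which are the constants.

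Let $g_m$ be a family of even metrics through $g_0$, equal to Schwarzschild$\,\times S^2$ of mass $m$ for $r\ge1$. At $m=0$, the integral $\int\partial_m\mathcal H(g_m,\epsilon)$ is a nonzero ADM flux. So the linearization in $(\pi,m)$ is onto. It has a right inverse $\mathcal T$ that differs from the operator above by lower-order terms.

Write $\mathcal Tu=(g_u,m_u)$. For small $\lambda$, the implicit function theorem solves
$$\mathcal H(g_{m_u}+\lambda\dot g+g_u,\ \epsilon+\lambda\,d\dot{\mathcal A})=0$$
with $u=O(\lambda^2)$ in $H^l_0$, where $l$ is large and fixed. This equation for $u$ is elliptic of order zero, with principal symbol close to one. Hence $u$ is smooth. $\square$

For example, take any even $\mathfrak u(2)$-valued one-form supported in the unit ball of $\mathbb R^3$ as the perturbation of $B$. It solves the linearized constraint, so the data can carry a non-abelian field. Also, any even $\dot{\mathcal A}$ supported in $r<1$ can be completed to a linearized solution, because its contribution $-2\operatorname{curl}_y\dot{\mathcal A}$ has mean zero. So the data can excite massive modes at every angular frequency.
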